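\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\SoXSt}{\ensuremath{\mathbb S^1\times\mathbb S^2}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\scri}{\mathscr I^+}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\en}{\mathbf e}

\begin{document}

\title{NO COSMOLOGICAL BLACK HOLES IN THE GOWDY CLASS\\
LARGE PERTURBATIONS OF THE NARIAI SOLUTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Gowdy symmetric vacuum solutions with a positive cosmological
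constant on \SoXSt, on $\mathbb S^3$ and on lens spaces never form cosmological
black holes, however large the initial data. Each solution collapses globally, or
lies entirely in the past of a smooth conformal boundary, or is an eternal
critical solution with no such boundary. The first two cases are open, and
collapse is characterized by an inequality on a single symmetry orbit. The
absence of black holes had been suggested by numerical work of Beyer and of
Beyer, Escobar and Frauendiener.
\end{abstract}

\section*{Introduction and motivation}

Accelerated expansion explains the uniformity of the universe only if it works
for initial states which are far from uniform. For the vacuum equations
\begin{equation}\label{eq:EFE}
G_{\mu\nu}+\Lambda g_{\mu\nu}=0,\qquad \Lambda>0,
\end{equation}
this expectation is the cosmic no-hair conjecture \cite{GH,HM}: late observers in
a generic expanding solution should see de Sitter space. It is known for most
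Bianchi types \cite{Wald}, near de Sitter-like solutions
\cite{Friedrich,Ringstrom}, and for Gowdy symmetry on $\mathbb T^3$ \cite{AR};
see also \cite{CHSV}. In the large data results, the topology or the symmetry
type rules out recollapse.

On \SoXSt{} expansion and collapse compete. They are balanced in the Nariai
solution \cite{Nariai},
\[
g=(-dt^2+\cosh^2t\,d\rho^2+g_{\mathbb S^2})/\Lambda .
\]
Beyer \cite{BeyerI} showed that it has no patch of smooth conformal boundary, and
that homogeneous perturbations tip it to one side or the other; see also
\cite{FK}. Bousso \cite{Bousso} argued in spherical symmetry that inhomogeneous
perturbations can do both at different places. The result is a cosmological black
hole solution: a spacetime which has a piece of future conformal boundary $\scri$
and also events that cannot send signals to it.

Beyer \cite{BeyerII,BeyerTalk} looked for such solutions in the Gowdy class
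\cite{Gowdy,Chrusciel}. In his numerical evolutions, small perturbations either
collapsed everywhere or expanded everywhere, with a critical solution in between.
Preliminary results reported in \cite{BeyerTalk} pointed to black holes for large
perturbations. Later computations by Beyer, Escobar and Frauendiener \cite{BEF},
for a three-parameter family of data, suggested instead that Gowdy solutions
never form cosmological black holes. We prove this for all smooth Gowdy data,
with no smallness, polarization or genericity assumption.

\section*{Large perturbations and cosmological black holes}

Let $\Sigma$ be \SoXSt, $\mathbb S^3$ or a lens space, with an effective action
of $\mathbb T^2$. Let $(M,g)$ be the maximal future development of smooth
invariant data for Eq.~\eqref{eq:EFE} on $\Sigma$. The orbits have area
$4\pi^2R$, and $R$ vanishes on two axes. We call an orbit \emph{strongly trapped}
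if $R$ decreases to the future there and
\[
g(\nabla\log R,\nabla\log R)<-4\Lambda/3 .
\]

\begin{theorem}\label{thm}
Exactly one of the following holds.
\begin{itemize}
\item[\rm(I)] \emph{Global collapse.} The lengths of all causal curves in $M$ are
uniformly bounded, and $R\to0$ along every future inextendible one.
\item[\rm(II)] \emph{Global expansion.} There is a smooth spacelike conformal
boundary $\scri\cong(0,\pi)\times\mathbb T^2$, and $M=I^-(\scri)$. The future
boundary of the orbit space is acausal and consists of $\scri/\mathbb T^2$ and
its two endpoints. All null geodesics orthogonal to the orbits are future
complete.
\item[\rm(III)] \emph{Critical case.} There is a timelike curve of infinite
length whose past meets every orbit.
\end{itemize}
In cases {\rm(I)} and {\rm(III)} there is no patch of smooth future conformal
boundary. Case {\rm(I)} holds if and only if some orbit is strongly trapped.
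Cases {\rm(I)} and {\rm(II)} are open in the $C^\infty$ topology on invariant
data.
\end{theorem}

All three cases occur among homogeneous solutions \cite{BeyerI}. The following
consequences are immediate.

\begin{corollary}
If $M$ has a patch of smooth future conformal boundary, then every event lies in
the past of $\scri$. Thus there are no cosmological black hole solutions in this
class. Every continuous path of data from case {\rm(I)} to case {\rm(II)}
contains a critical solution.
\end{corollary}

It is known that these symmetries exclude outer apparent horizons
\cite{Ida,Wang}. That statement is local and does not exclude event horizons, but
the sign behind it, Eq.~\eqref{eq:R} below, is basic here too. We classify first
singularities in the manner of Dafermos and Rendall \cite{DR}. The estimates near
$\scri$ are a local counterpart of those in \cite{AR}. The main difficulty is at
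the axes. For $\Lambda=0$ the equations decouple, and the axes are handled
\cite{Chrusciel,BCM} by the theory of radial wave maps on Minkowski space
\cite{CTZ,Struwe,Zhou}. For $\Lambda>0$ they do not decouple, so we prove the
regularity theorem that we need. Its energy and transport estimates are modeled
on \cite{CTZ} and on the equivariant self-gravitating case \cite{AGS}.

\section*{The orbit space and the field equations}

We scale to $\Lambda=3$. The letters $C,c$ denote positive constants which may
depend on the solution, and $f\simeq f'$ means $cf\le f'\le Cf$.

The action extends to $M$, and it is orthogonally transitive because there are
axes \cite{Chrusciel,BeyerII}. We transport null coordinates $u=t-\theta$,
$v=t+\theta$ from $\Sigma=\{t=0\}$, with reflection at the north axis $\theta=0$
and the south axis $\theta=\pi$. Then
\[
g=-\Omega^2du\,dv+R\left(e^P(dx^1+Q\,dx^2)^2+e^{-P}(dx^2)^2\right).
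\]
By global hyperbolicity the orbit space is a past set in the half strip,
\[
\cQ=\{0\le\theta\le\pi,\ 0\le t<T(\theta)\},
\]
where either $T\equiv\infty$ or $T$ is $1$-Lipschitz. In the second case let
$\cB$ be the graph of $T$, with endpoints $o_N$ and $o_S$. The lines $v=const$
are \emph{northbound rays} and the lines $u=const$ are \emph{southbound rays}.
They lift to the null geodesics orthogonal to the orbits. On the north axis
$R_v=-R_u>0$.

Regard $\Phi=(P,Q)$ as a map to the hyperbolic plane with metric
$dP^2+e^{2P}dQ^2$ and connection $D$. With $r=\sqrt R$ and $\ell=\log r$,
Eq.~\eqref{eq:EFE} becomes
\begin{align}
R_{uv}&=\tfrac32\Omega^2R,\label{eq:R}\\
\partial_u(\Omega^{-2}r_u)&=-\tfrac14r\,\Omega^{-2}|\Phi_u|^2,\label{eq:Ray}\\
D_u(r\Phi_v)&=-r_v\Phi_u,\label{eq:WM}\\
(\log\Omega)_{uv}&=\ell_u\ell_v-\tfrac14\Phi_u\cdot\Phi_v.\label{eq:Om}
\end{align}
These equations, and their consequences, also hold with $u$ and $v$ exchanged.
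Put $\cH=4\Omega^{-2}\ell_u\ell_v$ and $m=r^3(\cH-1)$, a multiple of the Hawking
mass of the orbits. Then
\begin{equation}\label{eq:m}
m_u=-r^2\Omega^{-2}r_v|\Phi_u|^2,\qquad
\partial_u\log|R_v|=3\ell_u/\cH\quad\text{where }\cH\ne0 .
\end{equation}
An orbit is strongly trapped if and only if $r_u,r_v<0$ and $m>0$.

We use the following facts throughout. By Eq.~\eqref{eq:R}, $R_v$ increases
strictly with $u$. By Eq.~\eqref{eq:Ray}, $r$ is a concave function of the affine
parameter on each ray. In particular, once $r_u<0$ on a northbound ray, it stays
negative and $\Omega^2/|r_u|$ does not increase. In a region with $r$ and $v$
bounded, $r_u,r_v<0$ and $\Omega^2\le C|r_u|$, every causal curve has length at
most
\begin{equation}\label{eq:length}
\int\Omega\sqrt{du\,dv}\le C\Big(\int|dr|\Big)^{1/2}\Big(\int dv\Big)^{1/2}\le C.
\end{equation}
Finally, consider the northbound rays which leave a compact segment
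$\{u_0\}\times[v_0,v_1]\subset\cQ$ off the axes. On them $r_u\le C\Omega^2$, so
$R_{uv}\ge c\,\partial_u r^3$ and
\begin{equation}\label{eq:run}
R_v\ge cr^3-C ,
\end{equation}
with constants determined by the segment.

A point of $\cB$ is a \emph{first point} if the rest of its past rays lies in
$\cQ$. Every point of the half strip outside $\cQ$ has a first point in its
causal past, as one sees by minimizing $t$.

\begin{lemma}\label{lem:cont}
Let $p=(u_1,v_1)$ be a first point off the axes. Then $\log R$ is unbounded on
every rectangle $[u_0,u_1]\times[v_0,v_1]\setminus\{p\}$.
\end{lemma}

\begin{proof}
Suppose it is bounded. We have $R_u(u,v_0)\le R_u(u,v)\le R_u(u,v_1)$, and the
outer terms change sign at most once. Hence $f(u)=1+\sup_v|r_u|$ is integrable,
and so is $\tilde f(v)=1+\sup_u|r_v|$. Eq.~\eqref{eq:WM} and Gronwall's
inequality give $|\Phi_u|\le Cf$ and $|\Phi_v|\le C\tilde f$. Thus $\Phi$ is
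bounded, $\log\Omega$ is bounded by Eq.~\eqref{eq:Om}, and $f,\tilde f$ are
bounded by Eq.~\eqref{eq:R}. All further derivatives satisfy linear equations
along the rays and are bounded by induction. The solution therefore extends
smoothly to $p$, and local existence contradicts maximality.
\end{proof}

\section*{Boundary points away from the axes}

\begin{proposition}\label{prop:int}
Let $p$ be a first point off the axes. No null segment of $\cB$ issues from $p$,
and $p$ is of one of two types.
\begin{itemize}
\item \emph{Contracting:} $R\to0$ at $p$, all orbits near $p$ are strongly
trapped, and causal curves near $p$ have bounded length.
\item \emph{Expanding:} $R\to\infty$ at $p$, and $\cB\times\mathbb T^2$ is a
smooth spacelike conformal boundary near $p$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Contracting points.} Suppose $R$ is bounded on a past rectangle of $p$. By
Lemma~\ref{lem:cont} and concavity, $r\to0$ along both past rays of $p$. So
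$r_u<0$ somewhere on the northbound one and $r_v<0$ somewhere on the southbound
one. The same holds on neighboring rays. Near $p$ we obtain $r_u,r_v<0$ and
$\Omega^2\le C\min(|r_u|,|r_v|)$. Then
$|\partial_u\log|R_v||=\frac34\Omega^2r/|r_v|\le C$, and so
$-R_u\simeq-R_v\simeq1$. It follows that $R\to0$ at $p$, that no null segment
issues from $p$, and that $\cH\ge cr^{-3}$. Eq.~\eqref{eq:length} bounds the
lengths.

\emph{Expanding points: first derivatives.} Otherwise there are points $p'$ in
the chronological past of $p$, arbitrarily close to it, with $r(p')$ arbitrarily
large. We work in the intersection of $\cQ$ with a rectangle which has past
corner $p'$, has its past edges in $\cQ$, and contains $p$ in its interior. By
Eq.~\eqref{eq:run}, $r_u,r_v\ge cr^2$ there. By Eq.~\eqref{eq:m}, $m\le C_1$ for
some $C_1>0$, and so $3/\cH-1\ge2-3C_1r^{-3}$.

Let $A=|\Phi_v|/\ell_v$ and $B=|\Phi_u|/\ell_u$. Eqs.~\eqref{eq:WM} and
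\eqref{eq:m} give $A_u\le\ell_u(B-(3/\cH-1)A)$. Therefore
$(\tilde A,\tilde B)=re^{C_1/r^3}(A,B)$ satisfies
\[
\tilde A_u\le\ell_u(\tilde B-\tilde A),\qquad
\tilde B_v\le\ell_v(\tilde A-\tilde B).
\]
Both functions are thus bounded by their maximum on the past edges, and
$A,B\le C/r$.

Now $\partial_u\log(\Omega^{-2}r_u)=-\frac14B^2\ell_u$ is integrable, so
$\Omega^{-2}r_u\simeq1$ and $\cH\ge c$. Also $|m_u|=\frac14r^2\cH B^2r_u\le Cr_u$,
so $\cH=1+O(r^{-2})$. For $z=1/r$ we have
$\partial_u\log|z_v|=3\ell_u(\cH^{-1}-1)$, and we conclude that
\[
-z_u\simeq-z_v\simeq1,\qquad z_{uv}=O(z),\qquad |\Phi_u|+|\Phi_v|\le C,\qquad
z^2\Omega^2=4z_uz_v/\cH .
\]
So $z$ is $C^1$ up to the boundary. By Lemma~\ref{lem:cont}, $\cB$ is the
spacelike curve $z=0$ near $p$.

\emph{Higher derivatives.} Let $W=(\ell,\log\Omega+\ell/2,P,Q)$. We claim that
$|\partial^kW|\le C_kr^k$ for all $k\ge1$. The field equations say
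\[
\ell_{uv}=-2\ell_u\ell_v+\tfrac34\Omega^2,\quad
(\log\Omega+\ell/2)_{uv}=\tfrac38\Omega^2-\tfrac14\Phi_u\cdot\Phi_v,\quad
D_u\Phi_v=-\ell_u\Phi_v-\ell_v\Phi_u .
\]
If the claim holds below order $k$, these equations give it for mixed derivatives
of order $k$. Since $\Phi_u$ is bounded, they also give
\[
\partial_u\partial_v^kW=\big(-\ell_u\operatorname{diag}(2,0,1,1)+O(1)\big)
\partial_v^kW+O(r^{k+1}).
\]
As $\ell_u>0$ and $du\simeq r^{-2}dr$, the claim follows for $\partial_v^kW$, and
likewise for $\partial_u^kW$.

Center the coordinates at $p$ and unwrap the orbits. By linear changes of
coordinates, arrange $z_u=z_v=-\frac12$ and $P=Q=0$ at $p$. Now magnify all four
coordinates by a factor tending to infinity. Our bounds are invariant under this
scaling, so the metric converges in $C^\infty_{\rm loc}(\{t<0\})$ to the de
Sitter metric $t^{-2}(-du\,dv+(dx^1)^2+(dx^2)^2)$.

\emph{Smoothness.} We use Friedrich's stability theorem \cite{Friedrich}: if
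vacuum data on a compact manifold develop a smooth compact future conformal
boundary, then so do all sufficiently close smooth data. In the magnified
solution take the slice $z=1$, with arclength $y$ across the orbits. Let a dot
denote the normal derivative, and let $k$ be the $yy$-component of the second
fundamental form. The constraints are
\[
\partial_y\dot\ell=-\tfrac14\dot\Phi\cdot\Phi_y,\qquad
2k\dot\ell+\dot\ell^2=3+\tfrac14(|\dot\Phi|^2+|\Phi_y|^2).
\]
Cut off $P,Q,\dot P,\dot Q$ outside $|y|\le5$ and let $y$ have period $20$. Add a
small bump outside $|y|\le5$ so that $\oint\dot\Phi\cdot\Phi_y\,dy=0$, and solve
the constraints for $\dot\ell$ and $k$. This gives data on $\mathbb T^3$ which
are as close as we wish to flat de Sitter data. They agree with ours on
$|y|\le5$, whose domain of dependence contains a neighborhood of $p$ in $\cQ$.
Friedrich's theorem provides the smooth boundary. The torus action extends freely
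to it. The functions $u,v,x^1,x^2$ are transported along null geodesics
transversal to it, so they remain smooth coordinates. The local completions
therefore fit together.
\end{proof}

\section*{Regularity of the axes}

In this section and the next, $o_N$ is a first point. We move it to $(0,0)$ and
write $\cK=\{v=0,\ u<0\}$ for its past ray. The same results hold for $o_S$.

\begin{proposition}\label{prop:axis}
There is no point of $\cK$ at which $R_u<0<R_v$.
\end{proposition}

\begin{proof}
Suppose $(u_0,0)$ is such a point. Choose torus coordinates
$(x^1,x^2)=(\rho,\phi)$ such that $\partial_\phi$ vanishes on the north axis, and
write
\[
g=e^{-2\gamma}\bar g+e^{2\gamma}(d\rho+Q\,d\phi)^2,\qquad
\bar g=-\bar\Omega^2du\,dv+R^2d\phi^2 .
\]
Let $\omega$ be the twist potential of $\partial_\rho$. Then
$\Psi=(\gamma,\omega)$ is a map, smooth across the axis, to the hyperbolic plane
with metric $d\gamma^2+\frac14e^{-4\gamma}d\omega^2$. In this proof $D$ and $\Rm$
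are the connection and curvature of that metric. With $V=3e^{-2\gamma}$, Geroch's
reduction \cite{Geroch,BEF} gives
\[
\overline{\operatorname{Ric}}=2\,d\Psi\cdot d\Psi+2V\bar g,\qquad
\bar\Box\Psi=\tfrac12\nabla V,\qquad |\nabla V|=2V .
\]
Define $e^{-2\beta}=-4\bar\Omega^{-2}R_uR_v$, so that $\beta=0$ on the axis. Then
\begin{gather}
\partial_v(\bar\Omega^{-2}R_v)=-2R\bar\Omega^{-2}|\Psi_v|^2,\qquad
\beta_v=R\big(|\Psi_v|^2/R_v+e^{2\beta}VR_v\big),\label{eq:beta}\\
D_u(r\Psi_v)=-r_v\Psi_u-\tfrac18r\bar\Omega^2\nabla V,\label{eq:Psi}
\end{gather}
and the same with $u$ and $v$ exchanged.

\medskip\noindent\emph{Step 1: energy bounds.}
For small $v_0>0$ we have $R_u<0<R_v$ on $\{u_0\}\times[u_0,v_0]$. Let
$\Delta=\cQ\cap\{u_0\le u\le v\le v_0\}$. The functions $R_v$ and
$-\bar\Omega^{-2}R_u$ are nondecreasing in $u$, hence at least $c$ on $\Delta$.
Their product is $e^{-2\beta}/4\le1/4$, so both are $\simeq1$. The functions
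$-R_u$ and $\bar\Omega^{-2}R_v$ have the same product, are nonincreasing in $v$,
and are $\simeq1$ on the axis. Therefore
\[
R_v\simeq-R_u\simeq\bar\Omega\simeq1,\qquad R\simeq v-u,\qquad 0\le\beta\le C .
\]
By Lemma~\ref{lem:cont}, $\Delta$ consists of all points of the triangle with
$u<0$.

By Eq.~\eqref{eq:beta}, $\int R|\Psi_u|^2du\le C$ on northbound rays. Hence
$|\gamma|\le C+C|\log R|^{1/2}$ and $V\le CR^{-1/4}$. Put
\[
a^2=1+R|\Psi_v|^2,\qquad b^2=1+R|\Psi_u|^2,\qquad \cE=\beta+v-u .
\]
Eqs.~\eqref{eq:beta} and \eqref{eq:Psi} give
\begin{equation}\label{eq:ab}
\cE_v\simeq a^2,\qquad-\cE_u\simeq b^2,\qquad |a_u|\le Cb/R,\qquad|b_v|\le Ca/R .
\end{equation}
Suppose that $\cE\le K(v-u)^{2\alpha}$ on the past of a point, where $K\ge1$ and
$0\le\alpha\le\frac14$. Integrate $|a_u|\le Cb/R$ and apply the Cauchy--Schwarz
inequality on dyadic ranges of $v-u$. At that point we get
\begin{equation}\label{eq:point}
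a^2\le CKR^{2\alpha-1},
\end{equation}
with $C$ independent of $K$ and $\alpha$. The case $\alpha=0$ gives
$|\Psi_v|\le C/R$ on $\Delta$.

\medskip\noindent\emph{Step 2: a Morawetz identity.}
The curves orthogonal to the level sets of $R$ have slope
$-du/dv=-R_v/R_u\simeq1$. Those which start on the axis near $o_N$ reach a small
fixed radius $R_1$ within $\Delta$. They define coordinates with
\[
\bar g=e^{2\beta}(-\nu^2d\tau^2+dR^2)+R^2d\phi^2,\qquad \nu|_{R=R_1}=1 .
\]
For $\Pi=\Psi_\tau/\nu$ and $X=\Psi_R$ the equations are
\begin{equation}\label{eq:polar}
\begin{aligned}
D_\tau\Pi&=(D_R+R^{-1})(\nu X)-\tfrac12\nu e^{2\beta}\nabla V,&
D_\tau X&=D_R(\nu\Pi),\\
\beta_R&=R(|\Pi|^2+|X|^2+e^{2\beta}V),&\nu_R&=-2R\nu e^{2\beta}V .
\end{aligned}
\end{equation}
Thus $\nu\simeq1$, $|\nu_R|\le C$, and the change of coordinates is bi-Lipschitz.
The range is $[\tau_0,0)\times[0,R_1]$, with $o_N$ at $\tau=R=0$. On it
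$u\le-cR$, so the solution is smooth up to $\tau=0$ where $R>0$. Note that
$\Pi+X=\Psi_v/R_v$.

Let $\sigma,\xi,\zeta$ be vector fields along $\Psi$ with $\sigma=0$ on the axis,
$\xi=(D_R+R^{-1})\sigma$, and
\[
D_\tau\xi=\nu(D_R+R^{-1})\zeta+f_1,\qquad D_\tau\zeta=\nu D_R\xi+f_2,\qquad
D_\tau\sigma=\nu\zeta+f_3 .
\]
Since $2R^2\sigma\cdot\xi=\partial_R|R\sigma|^2$, integration by parts gives
Hardy's inequality
\begin{equation}\label{eq:Hardy}
\int\varpi|\sigma/R|^2R\,dR\le\int\varpi|\xi|^2R\,dR
\end{equation}
for every nonincreasing weight $\varpi(R)\ge0$. For $\delta,\lambda\in(0,1)$ put
\begin{gather*}
\en=|\xi|^2+|\zeta|^2+|\sigma/R|^2,\qquad
j=R^{1-\delta}(\lambda\sigma-R\xi)\cdot\zeta,\\
k=\lambda R^{1-\delta}\sigma\cdot\xi+\tfrac12\lambda\delta R^{-\delta}|\sigma|^2
-\tfrac12R^{2-\delta}(|\xi|^2+|\zeta|^2).
\end{gather*}
Then $|j|+|k|\le CR^{2-\delta}\en$, and differentiation gives
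\begin{equation}\label{eq:Mor}
\begin{split}
j_\tau-\nu k_R={}&\nu R^{1-\delta}\Big[(1-\tfrac\delta2-\lambda)|\xi|^2
+(\lambda-\tfrac\delta2)|\zeta|^2+\lambda\delta(1+\tfrac\delta2)|\sigma/R|^2\Big]\\
&+\lambda R^{1-\delta}f_3\cdot\zeta
+O\big(R^{2-\delta}\sqrt{\en}\,(|f_1|+|f_2|)\big).
\end{split}
\end{equation}

\medskip\noindent\emph{Step 3: little energy stays near the axis.}
Let $(w-h,w)\in\Delta$ be close to $o_N$, with $h>0$. Put
\[
\cE_*=\cE(w-4h,w)\ge4h,\qquad
\mathcal P=\{w-3h\le u\le w-2h,\ u\le v\le w\}.
\]
We claim that for a fixed $\delta>0$ and all small $\eta$,
\begin{equation}\label{eq:inner}
\iint_{\mathcal P\cap\{v-u\le\eta h\}}a^2\,du\,dv\le C\eta^\delta h\,\cE_* .
\end{equation}
Take a cutoff $\chi(\tau,R)\ge0$ which equals $1$ on this set for all small
$\eta$, is nonincreasing in $R$, has $|\partial\chi|\le C/h$, and is supported in
$\{w-4h\le u\le v\le w-h\}$. On each $\tau$-slice of its support,
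$\int(|\Pi|^2+|X|^2)R\,dR\le\cE_*\le C$.

We use Eq.~\eqref{eq:Mor} with $\xi=\Pi$, $\zeta=X$ and $\lambda=\delta$, where
$\sigma$ is defined by $D_R(R\sigma)=R\Pi$. Here
$|f_1|+|f_2|\le C(\sqrt{\en}+R^{-1/4})$. Commuting derivatives gives
\[
D_R(Rf_3)=R\nu\Rm(X,\Pi)\sigma-\tfrac12R\nu e^{2\beta}\nabla V .
\]
Now $\Rm(X,\Pi)=\Rm(X+\Pi,\Pi)$ and $|X+\Pi|\le C/R$. Hence
\[
R|f_3|\le C\int_0^R(|\Pi||\sigma|+s^{3/4})\,ds .
\]
By the Cauchy--Schwarz inequality,
$\int_{R\ge s}\chi R^{-\delta}|X|\,dR\le C\delta^{-1/2}\chi(\tau,s)s^{-\delta}$.
Fubini's theorem and Eq.~\eqref{eq:Hardy} therefore give
\[
\lambda\int\chi R^{1-\delta}|f_3||X|\,dR\le
C\delta^{1/2}\Big(\int\chi R^{1-\delta}|\Pi|^2dR+h^{1-\delta}\Big),
\]
with $C$ independent of $\delta$. Fix $\delta$ so small that the first term is
absorbed by the $|\xi|^2$ term of Eq.~\eqref{eq:Mor}. No smallness of the energy
is needed for this. Integrate Eq.~\eqref{eq:Mor} against $\chi$. All other errors
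are $O(h^{1-\delta}\cE_*)$, so
\[
\iint\chi R^{1-\delta}(|\Pi|^2+|X|^2)\,dR\,d\tau\le Ch^{1-\delta}\cE_* .
\]
This implies Eq.~\eqref{eq:inner}.

\medskip\noindent\emph{Step 4: the energy decays like a power.}
We use a hole-filling argument \cite{Widman}. Fix $u_1<0$ and
$\alpha\in(0,\frac14]$. Let $K\ge1$ be the least constant with
$\cE\le K(v-u)^{2\alpha}$ on the compact set $\Delta\cap\{u\le u_1\}$. Let
$L\ge6$, and let $(w-h,w)$ be a point of this set so close to $o_N$ that Step~3
applies and $w-Lh\ge u_0$. Put $E=\cE(w-h,w)$ and $\bar E=K(Lh)^{2\alpha}$.

On the region
\[
\{w-Lh\le u\le w-2h,\quad w-3h\le v\le w,\quad v-u\ge\eta h\}
\]
we have $R\ge c\eta(w-u)$. So Eq.~\eqref{eq:ab} gives
\[
\partial_ua^2-\partial_vb^2\le
N\Big(\frac{h\,a^2}{(w-u)^2}+\frac{b^2}h\Big),\qquad N=N(\eta).
\]
Multiply by $\exp\big(-(N+1)(\frac h{w-u}+\frac{w-v}h)\big)$, which lies between
$e^{-4(N+1)}$ and $1$, and integrate over the region. The boundary terms have a
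favorable sign except on $u=w-Lh$ and $v=w$. Using Eqs.~\eqref{eq:point} and
\eqref{eq:ab} on these two sides, we get
\begin{align*}
\frac1h\iint_{\mathcal P\cap\{v-u\ge\eta h\}}a^2
&\le C_\eta\int_{w-3h}^wa^2(w-Lh,v)\,dv+C_\eta\int_{w-Lh}^{w-2h}b^2(u,w)\,du\\
&\le C_\eta\bar E/L+C_\eta(\bar E-E).
\end{align*}
By monotonicity of $\cE$ we have $hE\le C\iint_{\mathcal P}a^2$. Together with
Eq.~\eqref{eq:inner}, this yields
\[
E\le(C\eta^\delta+C_\eta/L)\bar E+C_\eta(\bar E-E).
\]
The constants do not depend on $L$, $K$, $\alpha$ or $u_1$. Choose $\eta$ and
then $L$ so that the first bracket is at most $\frac12$. Then
$E\le\vartheta L^{2\alpha}Kh^{2\alpha}$ with
$\vartheta=(C_\eta+\frac12)/(C_\eta+1)<1$. Choose $\alpha$ so that
$\vartheta L^{2\alpha}<1$.

Outside a fixed neighborhood of $o_N$ we have $\cE\le C(v-u)$, by Step~1 and
smoothness. Hence $K\le\max(C,\vartheta L^{2\alpha}K)$, and $K$ is bounded
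independently of $u_1$. Eq.~\eqref{eq:point} now gives
\begin{equation}\label{eq:sub}
|\Psi_v|\le CR^{\alpha-1}\quad\text{on }\Delta .
\end{equation}
On $v=v_0$ the map $\Psi$ is bounded by Step~1. Integrating from there, we see
that $\Psi$ and $V$ are bounded on $\Delta$.

\medskip\noindent\emph{Step 5: second derivatives.}
Now take $\sigma=X$, $\xi=(D_R+R^{-1})X$ and $\zeta=D_R\Pi$. By
Eq.~\eqref{eq:polar}, $f_3=\nu_R\Pi$ and
\begin{align*}
f_1&=2\nu_R\zeta+(\nu_{RR}+\nu_R/R)\Pi+\nu\Rm(\Pi,X)X,\\
f_2&=\nu_R(\xi+D_RX)+\nu_{RR}X-\tfrac12D_R(\nu e^{2\beta}\nabla V)
+\nu\Rm(\Pi,X)\Pi .
\end{align*}
All integrals are over $[0,R_1]$. Let $F=1+\int(|\xi|^2+|\zeta|^2)R\,dR$ and
$n=|\Pi|+|X|$. By Eq.~\eqref{eq:sub}, $n\le2|X|+CR^{\alpha-1}$. Since
$\partial_R|RX|^2=2R^2X\cdot\xi$, it follows that $R^2n^2\le C\sqrt F$.

The terms of $f_1,f_2$ without curvature are $O(\sqrt{\en}+1+n+R^2n^3)$. They are
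therefore $O(\sqrt F)$ in $L^2(R\,dR)$. Since $\Rm(\Pi,X)=\Rm(\Pi+X,X)$, the
curvature terms are $O(R^{\alpha-1}(|X|^2+|X|/R))$. On a dyadic interval $J$ the
energy bounds $\int_J|X|\,dR$, and the Gagliardo--Nirenberg inequality gives
\[
\int_J|X|^4dR\le C\Big(\int_J|X|\,dR\Big)^2\int_J(|D_RX|^2+|X/R|^2)\,dR
\le C\int_J\en\,dR .
\]
Altogether,
\[
\int\sqrt{\en}\,(|f_1|+|f_2|)R\,dR\le CF+C\int R^\alpha\en\,dR .
\]
Let $I=\int j\,dR$ with $\delta=1-\alpha/2$ and $\lambda=\frac12$, so that
$|I|\le C_0F$. Boundary terms at $R_1$ are bounded. The energy identity for
$(\xi,\zeta)$ and Eq.~\eqref{eq:Mor} give
\[
\frac d{d\tau}\big((C_0+1)F-I\big)\le
CF+\int(CR^\alpha-cR^{\alpha/2})\,\en\,dR\le CF .
\]
Hence $F$ is bounded.

\medskip\noindent\emph{Step 6: continuation.}
Regard $U=(\Pi,\partial_x\Psi)$, in components, as a function on the Euclidean
disc $|x|=R\le R_1$. By Step~5, $|U|$ is bounded in $H^1$ and so in every $L^q$
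with $q<\infty$. Hence $U$ itself is bounded in $H^1$. The first line of
Eq.~\eqref{eq:polar} is a symmetric hyperbolic system for $U$ with quadratic
nonlinearity. The second line reads
\[
\partial_x\beta=x(|U|^2+e^{2\beta}V),\qquad
\partial_x\log\nu=-2xe^{2\beta}V .
\]
It gives $\|\beta\|_{H^2}+\|\nu\|_{H^3}\le C(1+\|U\|_\infty)$. Put
$N_k=2+\|U\|_{H^k}$. The standard energy estimate and the Brezis--Gallouet
inequality \cite{BG}, $\|U\|_\infty^2\le C\log N_2$, give
\[
N_2'\le C(1+\|U\|_\infty^2)N_2\le CN_2\log N_2 .
\]
So $N_2$ and $\|U\|_\infty$ are bounded. Moser's inequalities then give
$\|\beta\|_{H^{k+1}}+\|\nu\|_{H^{k+1}}\le C_kN_k$ and $N_k'\le C_kN_k$ for every
$k$.

The function $Q$ is recovered from $Q_R=\pm Re^{-4\gamma}\omega_\tau/\nu$. So the
data which $g$ induces on the solid tori $\{\tau=const,\ R\le R_1\}$ are
uniformly Riemannian and bounded in every $C^k$. By local existence and
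maximality, the geodesic along the axis continues in $M$ for a proper time at
least $c$ beyond each of them. But its remaining length is $O(|\tau|)$, a
contradiction.
\end{proof}

\section*{The endpoints of the axes}

By Proposition~\ref{prop:axis} and monotonicity, near $o_N$ either $R_u\ge0$ on
$\cK$, or $R_u,R_v<0$ on $\cK$. We call $o_N$ \emph{expanding} in the first case
and \emph{contracting} in the second. Fix $u_0<0$ such that these signs hold for
$u\ge u_0$. Let $\cC_N$ be the maximal future null segment of $\cB$ issuing from
$o_N$. It may be trivial, that is, equal to $\{o_N\}$.

\begin{proposition}\label{prop:exp}
If $o_N$ is expanding, then $\cK$ is future complete and $\cC_N$ is trivial.
\end{proposition}

\begin{proof}
Suppose $\cK$ has finite affine length. Then $r$ is bounded on it, and
Eq.~\eqref{eq:Ray} with $r_u\ge0$ bounds $\int_{\cK}\Omega^{-2}|\Phi_u|^2du$. By
the Cauchy--Schwarz inequality, $\int_{\cK}R|\Phi_u|\,du<\infty$.

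Eq.~\eqref{eq:WM} implies, almost everywhere,
\[
\partial_u(R|\Phi_v|)-\partial_v(R|\Phi_u|)\le
\max(R_u,0)\,|\Phi_v|+\max(-R_v,0)\,|\Phi_u| .
\]
Consider the region $\{u_0\le u\le v,\ u_0/2\le v\le0\}$. Where $R_u>0$ we have
$R\ge R(u_0,v)\ge c$ and $R_u\le R_u(u,0)$. Where $R_v<0$ we have
$R\ge R(u,0)\ge c$ and $-R_v\le-R_v(u_0,v)\le C$. So for large $N$ the weight
$\varpi=e^{N(v-R(u,0))}\simeq1$ satisfies
\[
\partial_u(\varpi R|\Phi_v|)-\partial_v(\varpi R|\Phi_u|)\le0 .
\]
Integrate over the part $u\le u_1$ and let $u_1\to0$. The flux through the axis
is bounded by the fluxes through $u=u_0$ and $\cK$, which are finite. Since
$P=2\gamma-\log R$, the quantity $R|\Phi_v|$ tends to $R_v$ at the axis. Hence
$\int^0R_v(v,v)\,dv<\infty$. It follows that
$R(u,0)\le\int_u^0R_v(v,v)\,dv\to0$, which contradicts $R_u\ge0$. So $\cK$ is
complete, and $R_v(u,0)\to\infty$ by Eq.~\eqref{eq:R}.

If $\cC_N$ is nontrivial, then $\cQ$ contains a rectangle $[u_0,0)\times[0,v_0]$.
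After shrinking it, $R_v>0$ there. By Eq.~\eqref{eq:Ray},
$\partial_u\log R_v=\frac34\Omega^2r/r_v$ increases with $v$. So
$R_v(u,v)\to\infty$ uniformly in $v$ as $u\to0$, and $r(u,v_0/2)\to\infty$. For
$u$ near $0$, Eq.~\eqref{eq:run} then makes $r$ blow up before $v=v_0$, a
contradiction.
\end{proof}

\begin{proposition}\label{prop:con}
If $o_N$ is contracting, then $R\to0$ at every point of $\cC_N$, and causal
curves near $o_N$ have bounded length.
\end{proposition}

\begin{proof}
For small $v_0>0$ we have $R_u<0$ on $\Delta=\cQ\cap\{u_0\le u\le v\le v_0\}$.
There $\kappa=\Omega^2/|r_u|$ is nonincreasing in $u$, hence bounded.
Eq.~\eqref{eq:R} gives $R_v\le K$ for a constant $K>0$, so $R\le K(v-u)$. For
$u\ge u_0$ and $v\ge0$ we have $R_v<0$, and so $R\le R(u,0)\le K|u|$. This proves
the first claim. Eq.~\eqref{eq:length} bounds the lengths in
$\Delta\cap\{v\ge0\}$.

For $v<0$ we compare areas and volumes, as in \cite{TG,CM}. The function $R-2Kv$
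decreases along future causal curves. For small $\epsilon$ let
\[
S_\epsilon=\{R-2Kv=\epsilon,\ v<0\},\qquad
G_\epsilon=\{R-2Kv<\epsilon,\ v<0\},
\]
taken in $\Delta$ and lifted to $M$. The metric of $\cQ$ is
$\frac\kappa{2r}(dR-R_v\,dv)\,dv$, and $\kappa$ is nondecreasing in $R$ at fixed
$v$. With $\kappa$ and $r$ evaluated on $S_\epsilon$, we obtain
\[
\operatorname{Area}S_\epsilon\ge c\int\kappa^{1/2}r^{3/2}dv,\qquad
\operatorname{Vol}G_\epsilon\le C\int\kappa r^3dv .
\]
Therefore
\begin{equation}\label{eq:iso}
\operatorname{Vol}G_\epsilon\le C\epsilon^{3/4}\operatorname{Area}S_\epsilon .
\end{equation}

Suppose the lengths in $\Delta\cap\{v<0\}$ are unbounded. Then this set contains
causal curves of length $2$ which converge to $o_N$. Let $O_n$ be the orbits at
their future ends, and let $d_n$ be the Lorentzian distance to $O_n$. The past
cut locus of $O_n$ has measure zero \cite{TG}. So for almost every $\epsilon$,
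all these cut loci meet $S_\epsilon$ in null sets. Fix such an $\epsilon$ and a
compact set $S'\subset S_\epsilon$ with half its area. For large $n$ we have
$d_n\ge2$ on $S'$.

Follow the maximizing geodesics from $S'$ toward $O_n$ for unit time. They stay
in $G_\epsilon$, and those which start off the cut locus are disjoint. Since
$\operatorname{Ric}=3g$, Raychaudhuri's equation bounds their expansion below by
$-3\coth d_n\ge-3\coth1$. Their unit tangents have scalar product of modulus at
least $1$ with the unit normal of $S_\epsilon$. Hence
$\operatorname{Vol}G_\epsilon\ge\frac12e^{-3\coth1}\operatorname{Area}S_\epsilon$.
This contradicts Eq.~\eqref{eq:iso} for small $\epsilon$.
\end{proof}

\section*{Collapse, expansion and critical solutions}

One more lemma is needed to show that critical solutions live forever.

\begin{lemma}\label{lem:time}
There is a universal $\epsilon_0>0$ with the following property. Suppose that
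$r_u,r_v\le0$ at a point off the axes, and that $r$ tends to zero along both its
future rays. Then the rectangle spanned by these rays contains a strongly trapped
orbit or a timelike curve of length $\epsilon_0$.
\end{lemma}

\begin{proof}
The equations are invariant under scaling of $r$ and reparametrization of $u$ and
$v$. So we may put the point at $(0,0)$, with $r=1$ there and $\Omega=1$ on both
rays. Fix a small $\eta$. By concavity $u|r_u|\ge1-r$ on $v=0$, so there is a
first $s_1$ with $s_1|r_u(s_1,0)|=\eta$. Up to $s_1$ we have $r\ge1-\eta$, and
Eq.~\eqref{eq:Ray} gives $\int|\Phi_u|\,du\le3\sqrt\eta$. Define $s_2$ likewise
on $u=0$.

Consider $[0,s]\times[0,s_2]$ with $s=\min(s_1,\eta^3/s_2)$. As long as
$\frac12\le r,\Omega\le2$, Eq.~\eqref{eq:R} gives $R_u=R_u(u,0)+O(s_2)$ and
$R_v=R_v(0,v)+O(s)$. From this and Eq.~\eqref{eq:WM},
\[
\int\sup_v|r_u|\,du+\int\sup_u|r_v|\,dv\le C\eta,\qquad
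\int\sup_v|\Phi_u|\,du+\int\sup_u|\Phi_v|\,dv\le C\sqrt\eta ,
\]
with universal constants. Eq.~\eqref{eq:Om} then shows
$|r-1|+|\Omega-1|\le C\eta$. By continuity and Lemma~\ref{lem:cont}, the whole
rectangle lies in $\cQ$, avoids the axes and obeys these bounds.

If $ss_2=\eta^3$, its diagonal has length at least $\frac12\eta^{3/2}$. Otherwise
$s=s_1$ and $s_1s_2<\eta^3$. At the future corner we then have $s_1R_u\le-\eta$
and $s_2R_v\le-\eta$, so $\cH\ge c/\eta>1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Suppose first that $T<\infty$. Let $\cC_N,\cC_S$ be the maximal future null
segments of $\cB$ from $o_N,o_S$, and let $\cA=\cB\setminus(\cC_N\cup\cC_S)$. The
past endpoint of a maximal null segment of $\cB$ is a first point. By
Proposition~\ref{prop:int} it must be $o_N$ or $o_S$. So $\cA$ is an acausal open
arc of first points, possibly empty. Their type is locally constant, hence
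constant. If $\cA\ne\emptyset$, then $o_N$ and $o_S$ are first points too. By
Propositions~\ref{prop:exp} and \ref{prop:con}, $R\to0$ on each of $\cC_N,\cC_S$
which is nontrivial.

\emph{$\cA$ is nonempty and expanding.} The endpoint $o_N$ is not contracting,
since otherwise $R$ would be bounded near the end of $\cA$. The same holds for
$o_S$. By Proposition~\ref{prop:exp}, $\cB=\cA\cup\{o_N,o_S\}$. Put
$\scri=\cA\times\mathbb T^2$. From any event, a timelike curve which leaves the
axes and then keeps $\theta$ fixed reaches $\scri$. After finitely many
reflections each ray ends on $\cA$ or at an endpoint, and in both cases it is
complete. This is case (II).

\emph{$\cA$ is nonempty and contracting.} If $o_N$ were expanding, then $\cC_N$
would be trivial, and we would have $R_u\ge0$ and $R\ge c$ for $v\ge0$ near
$o_N$. This is impossible, so both endpoints are contracting and $R\to0$ on
$\cB$. Near a point of $\cC_N\setminus\{o_N\}$ we have $r_v<0$. Its northbound
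past ray lies in $\cQ$ and has $r\to0$, so also $r_u<0$ and $\Omega^2\le C|r_u|$
near the point. By Eq.~\eqref{eq:length} and Propositions~\ref{prop:int} and
\ref{prop:con}, every point of the compact set $\cQ\cup\cB$ has a causally convex
neighborhood in which lengths are bounded. A finite cover gives case (I).
Strongly trapped orbits exist by Proposition~\ref{prop:int}.

\emph{The collapse criterion.} Conversely, take any solution with a strongly
trapped orbit. Consider the northbound rays from a short southbound segment
through it, on which $m\ge m_0>0$. Along them $r_u<0$. By Eq.~\eqref{eq:m},
$m\ge m_0$ as long as $r_v<0$, while $r_v=0$ would give $m<0$. So $r_v<0$
persists, the rays never reach the axis, and $T<\infty$. Moreover
$|\partial_u\log|R_v||\le3r^2|r_u|/m_0$, so $R_v\le-c$ on all of them. Two of
them therefore cannot end on $\cC_N$, where $R\to0$, and at most one ends on
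$\cC_S$. So one ends on $\cA$ with $R$ bounded, and we are in the preceding case.

\emph{The remaining solutions.} These have $T\equiv\infty$ or $\cA=\emptyset$,
and they contain no strongly trapped orbit.

If $\cA=\emptyset$, then $\cC_N$ and $\cC_S$ meet at a point $p$ whose past is
all of $\cQ$, and $R\to0$ on $\cB$. There are points with $r_u,r_v<0$ near every
interior point of a nontrivial segment, and so arbitrarily near $p$.
Lemma~\ref{lem:time} gives timelike curves of length $\epsilon_0$ arbitrarily
near $p$. We join a sequence of them which converges to $p$.

If $T\equiv\infty$, take a maximum point of $R$ on $t=4\pi n$ for each $n\ge1$.
There $R_u=R_v$, so Lemma~\ref{lem:time} or its time reverse applies. No orbit
with $t\ge\pi$ is strongly trapped to the past, because its past rays reach the
axes. So each slab $|t-4\pi n|\le\pi$ contains a timelike curve of length
$\epsilon_0$, and these curves can be joined.

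In both situations we obtain a timelike curve of infinite length whose past is
$\cQ$. Its lift orthogonal to the orbits gives case (III). The three cases are
exclusive, because lengths are unbounded in (II) and (III), and no curve has all
of $\cQ$ in its past in (II).

\emph{Patches of conformal boundary.} The Killing fields extend to any smooth
patch and restrict to linearly independent conformal Killing fields of it. Two
such fields on a Riemannian $3$-manifold cannot be pointwise proportional on an
open set. So they are independent near some point of the patch, and $R\to\infty$
there. A ray starting near this point ends on the patch without meeting an axis.
Thus $T<\infty$ and $R$ is unbounded, which happens only in case (II).

\emph{Openness.} Strongly trapped orbits persist under perturbation by Cauchy
stability, so (I) is open. In case (II) take $p\in\cA$ and a short southbound
segment in $\cQ$ which crosses the northbound past ray of $p$ close to $p$.
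Choose a later point on this ray where $r$ is very large. By Eq.~\eqref{eq:run},
$r$ increases along the southbound ray from that point, and this ray leaves $\cQ$
within the $v$-range of the segment. The argument uses only the solution on a
compact set, so it applies to all nearby data. For these, $T<\infty$ and $R$ does
not tend to zero on $\cB$. They are therefore in case (II).
\end{proof}

In summary, the global alternative between collapse and expansion found
numerically in \cite{BeyerII,BeyerTalk,BEF} holds for Gowdy data of any size, and
eternal critical solutions separate the two regimes. Cosmological black holes on
these manifolds require less symmetry. Some finer questions remain. In case (II)
we have not shown that $\scri$ is smooth at its two limiting circles, so the
no-hair picture is established only for observers who do not converge to an axis.
We have also not shown that the critical parameter value in a given family is
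unique, or that critical solutions have the Nariai-like asymptotics reported in
\cite{BEF}.

\end{document}
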